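\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\alph{enumi})}

\title{Additive Polynomials and the Unirationality of\\ Conic Bundles over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every conic bundle over the projective line over a finite field is unirational, which answers a question of Yanchevski\u{\i}. If the surface is smooth, any two of its rational points lie on a rational curve. There is no restriction on the field or on the number of singular fibres. The parametrizations are built from power maps and from additive polynomials attached to Frobenius modules with a prescribed characteristic polynomial.
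\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with rational surfaces over finite fields. Iskovskikh \cite{Isk67} asked whether a conic bundle $V\to\PP^1$ is unirational over its ground field as soon as it has a rational point. He proved this for real closed fields, and Yanchevski\u{\i} did so for several classes of large fields (see \cite{Yan}). Over a finite field $\F_q$ a rational point always exists, and in 1990 Yanchevski\u{\i} asked whether $V$ is then always unirational (see \cite[Question 1.3]{Bou}).

Let $\delta$ be the number of singular geometric fibres of a relatively minimal model. For odd $q$, a positive answer was known in three situations. Koll\'ar and Mella \cite{KM} completed the case $\delta\le 7$. Mestre \cite{Mestre} treated fields with $q\ge 2^{\delta-3}\delta^2$; see also Koll\'ar and Szab\'o \cite{KS} for rational curves over large finite fields. Boughattas \cite{Bou} treated bundles whose non-split fibres lie over rational points, with the possible exception of one point of degree two and one point of odd degree. He also proved that $R$-equivalence is trivial under a slightly stronger hypothesis, and he deduced both statements in general from the function field analogue of a conjecture of Colliot-Th\'el\`ene and Sansuc. The constructions of Mestre and Boughattas use double covers of the line, and these cannot suffice in general (Remark~\ref{rem:double}).

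We answer Yanchevski\u{\i}'s question for all finite fields and all conic bundles. The surface $V$ is separably unirational, and if it is smooth then any two rational points are joined by a single rational curve (Theorem~\ref{thm:conic}). The same holds for fibrations into Severi--Brauer varieties. Unirationality extends to fibrations over $\PP^1$ into homogeneous spaces of connected linear groups (Theorem~\ref{thm:hom}). These results all come from one statement about polynomials (Theorem~\ref{thm:main}): \emph{if $P\in\F_q[T]$ does not vanish on all of $\F_q$ and $N\ge1$, then there is a nonconstant $f\in\F_q[X]$ such that every irreducible factor of $P(f(X))$ has degree divisible by $N$.}

Our main tool is taken from the work of Albert and Maier \cite{AM} on the inverse Galois problem, which builds on Matzat's theory of Frobenius modules \cite{Matzat}. Their representing matrices lie in Steinberg's cross section, so the characteristic polynomial of a specialization can be chosen freely. This choice dictates how a Frobenius element acts on the roots of the associated additive polynomial. They use it to place generators in a Galois group. We use it to push all nonzero roots into extensions of suitable degree, while keeping enough freedom to interpolate at finitely many points.

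A second ingredient is due to Hall \cite{Hall} and Pollack \cite{Pollack}. For $q$ large in terms of $P$, Pollack controls the factors of $P(X^{\ell^e}+c)$ by choosing $c\in\F_q$ with Weil's bound. A small field has too few constants for this. The new step is to make the roots of $P$ into eigenvectors of a power of the Frobenius map. On such elements, an additive polynomial with coefficients in $\F_q$ acts as multiplication by a scalar from a very large field, and Weil's bound can be applied to that scalar. For the factorization of $P(L(X))$ with $L$ additive in general, see \cite{Reis}.

It follows that the only geometrically rational surfaces over finite fields whose unirationality can still be in doubt are del Pezzo surfaces of degree one and Picard rank one (Corollary~\ref{cor:surfaces}). We do not treat them here; the first unirational examples were found in \cite{CLOP}. We also make no attempt to keep the degrees of our parametrizations small.

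\medskip
Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:method} prepares the three tools of the construction and ends with an outline of how they fit together. In Section~\ref{sec:poly} we construct the polynomial $f$, one prime divisor of $N$ at a time. Section~\ref{sec:brauer} uses it to split Brauer classes, and Section~\ref{sec:geom} contains the geometric results.

\section{Notation}\label{sec:notation}

\begin{center}
\begin{tabular}{lp{8.2cm}}
$k=\F_q$ & a finite field of characteristic $p$, with algebraic closure $\kbar$\\
$\deg x$ & the degree $[k(x):k]$ of an element $x\in\kbar$\\
$\ord x$ & the multiplicative order of $x\in\kbar^{\times}$\\
$v_r$ & the $r$-adic valuation on $\mathbb{Z}$, for a prime $r$\\
$L_{M,D}$ & the additive polynomial $\sum_i m_iX^{q^{Di}}$, where $D\ge1$ and $M=\sum_i m_iT^i\in k[T]$\\
$\Br(F)$ & the Brauer group of a field $F$
\end{tabular}
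\end{center}

\noindent
Conjugacy of elements of $\kbar$ refers to the ground field $k$ unless another field is named. A subset of $\kbar$ is \emph{stable} if it is a union of conjugacy classes.

A \emph{substitution} is a polynomial $f\in k[X]$ with $f'\neq0$. Substitutions are closed under composition, and $k(X)/k(f)$ is a finite separable extension. For $z\in\kbar$ we have $k(f(z))\subseteq k(z)$, hence
\begin{equation}\label{eq:div}
\deg f(z)\ \text{ divides }\ \deg z .
\end{equation}
In particular, if $B\subset\kbar$ is finite, stable and disjoint from $k$, then so is $f^{-1}(B)$.

An integral $k$-variety is \emph{unirational} if its function field embeds over $k$ into a purely transcendental extension of $k$. It is \emph{separably unirational} if this embedding can be chosen finite and separable.

\section{The Method}\label{sec:method}

\subsection{Frobenius Modules}

We need only Frobenius modules with constant coefficients. Let $D\ge1$ and let $\phi$ be the map $x\mapsto x^{q^D}$ on $\kbar$. Let $M=\sum m_iT^i\in k[T]$ be monic of degree $j$ with $m_0\ne0$, and let
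\[
C=\begin{pmatrix}
0&1&&\\
&\ddots&\ddots&\\
&&0&1\\
-m_0&-m_1&\cdots&-m_{j-1}
\end{pmatrix}
\]
be its companion matrix. The Frobenius module over $(\F_{q^D},\phi)$ with representing matrix $C^{-1}$ has as solutions the vectors $x\in\kbar^{\,j}$ with $\phi(x)=Cx$. Eliminating coordinates, as in the treatment of $\mathrm{SL}_n$ in \cite{AM}, gives $x_i=\phi^{i-1}(x_1)$ and $L_{M,D}(x_1)=0$. Thus the solution space is the set of roots of $L_{M,D}$, and $\phi$ acts on it with characteristic polynomial $M$. We record what will be used.

\begin{lemma}\label{lem:frob}
The polynomial $L=L_{M,D}$ is a substitution with the following properties.
\begin{enumerate}
\item If $v\neq0$ is a root of $L$, then $\deg v$ is divisible by $\ord\lambda$ for some root $\lambda$ of $M$.
\item If $y\in\kbar$ satisfies $\phi(y)=\zeta y$ with $\zeta\in\F_{q^D}$, then $L(y)=M(\zeta)\,y$.
\end{enumerate}
\end{lemma}

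\begin{proof}
We have $L'=m_0\ne0$, and $L$ acts on $\kbar$ as the $k$-linear operator $M(\phi)$.

a) The element $v$ is annihilated by $M(\phi)$ and by $\phi^{\deg v}-1$. As $v\ne0$, the polynomials $M$ and $T^{\deg v}-1$ have a common root $\lambda$.

b) Since $\phi$ fixes $\zeta$, we have $\phi^i(y)=\zeta^iy$ for all $i$.
\end{proof}

\subsection{Choosing the Characteristic Polynomial}

Part a) of Lemma~\ref{lem:frob} depends on the roots of $M$, and part b) on its values. The two can be controlled at the same time.

\begin{prop}\label{prop:charpoly}
Let $\ell\ne p$ be a prime and $a\ge1$. Let $U,W\in k[T]$ be coprime, with $W$ nonconstant. Then there is a monic irreducible polynomial $M\equiv U \pmod W$ with $M(0)\ne0$ all of whose roots have order divisible by $\ell^a$.
\end{prop}

\begin{proof}
Let $h=|(k[T]/W)^\times|$ and choose $s\ge a$ with $\ell^{s-a+1}\ge h+1$. Let $j$ run through the positive integers with $q^j\equiv1\pmod{\ell^s}$. By the prime polynomial theorem for arithmetic progressions \cite[Thm.~4.8]{Rosen}, there are $q^j/(hj)+O(q^{j/2}/j)$ monic irreducible polynomials of degree $j$ which are congruent to $U$ modulo $W$. Together they have $q^j/h+O(q^{j/2})$ roots in $\F_{q^j}^\times$.

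The elements of $\F_{q^j}^\times$ whose order is not divisible by $\ell^a$ form a subgroup of index at least $\ell^{s-a+1}$, so there are at most $q^j/(h+1)$ of them. For large $j$ one of the above roots therefore has order divisible by $\ell^a$. Its minimal polynomial is the required $M$.
\end{proof}

\subsection{Eigenvectors of the Frobenius Map}

Let $B\subset\kbar$ be a nonempty finite stable set with $0,1\notin B$. Choose $Q=q^d$ such that $B\subset\F_Q$, and such that $Q\equiv1\pmod4$ if $q$ is odd. For $n\ge2$ we put
\begin{equation}\label{eq:data}
R=Q-1,\qquad D=dR^n,\qquad Y=\{y\in\kbar\mid y^{R^{2n}}\in B\},
\end{equation}
and we write $\zeta_y=y^{q^D-1}$ for $y\in Y$. Thus $y^{q^D}=\zeta_y\,y$. The next result says that the fields $k(\zeta_y)$ grow much faster with $n$ than the number of conjugacy classes in $Y$.

\begin{prop}\label{prop:eigen}
In this situation the following hold.
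\begin{enumerate}
\item The set $Y$ is stable. It has at most $R^{2n+1}$ elements and at most $R(2n+2)^R$ conjugacy classes.
\item For every $y\in Y$ we have $\zeta_y\in\F_{q^D}$, $\ \deg\zeta_y\ge2^{n-1}$ and $y\notin k(\zeta_y)$.
\end{enumerate}
\end{prop}

\begin{proof}
For every prime $r\mid R$ and every $j\ge1$, the binomial theorem gives
\begin{equation}\label{eq:lte}
v_r(Q^j-1)=v_r(R)+v_r(j).
\end{equation}
(For $r=2$ this uses $4\mid R$.) Consequently, if $w$ divides a power of $R$, an element of order $w$ has degree $w/\gcd(w,R)$ over $\F_Q$.

a) Stability is inherited from $B$. Every $y\in Y$ satisfies $y^{R^{2n+1}}=1$. As $R$ is a product of at most $R$ primes, $R^{2n+1}$ has at most $(2n+2)^R$ divisors $w$. There are at most $w$ elements of order $w$, and each has at least $w/R$ conjugates. Hence they form at most $R$ classes.

b) By (\ref{eq:lte}) we have $q^D-1=R^{n+1}u$ with $u$ prime to $R$. Let $b=y^{R^{2n}}$. Since $b^R=1$ and $b\ne1$, we obtain
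\[
\zeta_y^{R^n}=b^{Ru}=1,\qquad \zeta_y^{R^{n-1}}=b^u\ne1 .
\]
The first equation shows that $\zeta_y\in\F_{q^D}$. By the second, $w=\ord\zeta_y$ satisfies $v_r(w)>(n-1)v_r(R)$ for some prime $r\mid R$. Then
\[
v_r\bigl(w/\gcd(w,R)\bigr)\ge(n-2)v_r(R)+1\ge n-1,
\]
so $\deg\zeta_y\ge2^{n-1}$. Finally $\zeta_y\ne1$, so $y$ does not lie in $\F_{q^D}$, which contains $k(\zeta_y)$.
\end{proof}

\subsection{Auxiliary Material}

We use Weil's bound in the following form \cite[Thm.~2.1]{Wan}. If $E$ is a finite field and $\psi$ is a nontrivial Dirichlet character modulo a polynomial of degree $s$ in $E[T]$, then
\begin{equation}\label{eq:weil}
\Bigl|\sum_{c\in E}\psi(T-c)\Bigr|\le(s-1)\sqrt{|E|}.
\end{equation}
The next lemma is a standard application, of the kind used in \cite{Pollack}.

\begin{lemma}\label{lem:weil}
Let $E\subset\kbar$ be a finite field and $\ell$ a prime. Let $y_1,\dots,y_m\in\kbar\setminus E$ be pairwise non-conjugate over $E$, and put $s=\sum_i[E(y_i):E]$. Assume that $\ell$ divides $|E(y_i)^\times|$ for all $i$ and that $\sqrt{|E|}>\ell^ms$. Then there is $c\in E^\times$ such that, for every $i$, the element $cy_i-1$ is not an $\ell$-th power in $E(y_i)$.
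\end{lemma}

\begin{proof}
Let $\chi_i$ be a character of order $\ell$ of $E(y_i)^\times$. For $\nu\in\{0,\dots,\ell-1\}^m$ put
\[
S_\nu=\sum_{c\in E}\ \prod_{i}\chi_i(cy_i-1)^{\nu_i}.
\]
None of the arguments is zero, since $y_i\notin E$. Thus $S_0=|E|$.

The minimal polynomials of the elements $1/y_i$ over $E$ are distinct, and their product has degree $s$. For $\nu\ne0$, the Chinese remainder theorem shows that $g\mapsto\prod_i\chi_i(g(1/y_i))^{\nu_i}$ is a nontrivial Dirichlet character modulo this product. Since $cy_i-1=-y_i(1/y_i-c)$, the estimate (\ref{eq:weil}) gives $|S_\nu|\le(s-1)\sqrt{|E|}$.

Let $\omega$ be a complex primitive $\ell$-th root of unity. The number of $c\in E$ with $\chi_i(cy_i-1)=\omega$ for all $i$ is
\[
\ell^{-m}\sum_\nu\omega^{-(\nu_1+\dots+\nu_m)}S_\nu\ \ge\ \ell^{-m}|E|-(s-1)\sqrt{|E|}\ >\ \sqrt{|E|}\ >\ 1 .
\]
So there is such an element $c\ne0$.
\end{proof}

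We also recall two facts on a global field $F$ of characteristic $p$ \cite[XI \S2, XII \S2]{Weil}. A class in $\Br(F)$ has only finitely many nonzero local invariants, and it vanishes if all of them do. Under a finite extension of local fields, the invariant is multiplied by the degree of the extension.

\subsection{Overview of the Method}

Given a finite set $B\subset\kbar$, we look for a substitution $f$ such that all elements of $f^{-1}(B)$ have degree divisible by $N$. By (\ref{eq:div}), a divisibility that has been achieved survives every further substitution. We may therefore treat the prime powers $\ell^a$ dividing $N$ one after the other. For $\ell=p$ an Artin--Schreier polynomial suffices. For $\ell\ne p$ the substitution is a composite of three maps:
\[
z\ \longmapsto\ x=z^{\ell^e}+1\ \longmapsto\ y=L(x)\ \longmapsto\ b=y^{R^{2n}} .
\]

We read this chain from right to left. The preimages $y$ of $B$ are eigenvectors of a power of the Frobenius map. Lemma~\ref{lem:weil} provides scalars $c$ such that $cy-1$ is not an $\ell$-th power, and $L$ is chosen so that $L(cy)=y$. The other preimages of $y$ under $L$ differ from $cy$ by nonzero roots of $L$. They cause no trouble, because the characteristic polynomial of the Frobenius module forces these roots to have degree divisible by $\ell^a$. In the remaining case $x=cy$, extracting an $\ell^e$-th root of $cy-1$ produces the required degree.

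\section{Polynomials with Factors of Prescribed Divisibility}\label{sec:poly}

\subsection{The Prime $p$}

\begin{prop}\label{prop:p}
Let $B\subset\kbar^\times$ be finite and $a\ge1$. There is a substitution $f$ such that $p^a$ divides $\deg z$ for all $z\in f^{-1}(B)$.
\end{prop}

\begin{proof}
Choose a multiple $d$ of $p^{a-1}$ with $B\subset\F_{q^d}$ and let $f=X^{q^d}-X$. If $f(z)=b\in B$, then $z^{q^{di}}=z+ib$ for all $i$. Hence $z$ has degree $p$ over $\F_{q^d}$, that is, $\operatorname{lcm}(\deg z,d)=pd$. This gives $v_p(\deg z)=v_p(d)+1\ge a$.
\end{proof}

\subsection{The Primes $\ell\ne p$}

Fix a prime $\ell\ne p$ and $a\ge1$. Let $B\subset\kbar$ be a nonempty finite stable set which is disjoint from $k$, and assume that
\begin{equation}\label{eq:hyp}
\ell-1\ \text{ divides }\ \deg b\quad\text{for all }b\in B .
\end{equation}
We define $R$, $D$ and $Y$ by (\ref{eq:data}), where $n\ge2$ is so large that
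\begin{equation}\label{eq:n}
2^{2^{n-2}}>\ell^{R(2n+2)^R}\cdot R^{2n+1}.
\end{equation}
This is possible because $R$ does not depend on $n$.

Let $\zeta_1,\dots,\zeta_h$ represent the conjugacy classes of the elements $\zeta_y$, $y\in Y$, and put $E_i=k(\zeta_i)$. Since $\zeta_{y^q}=\zeta_y^{\,q}$, we can pick from each conjugacy class in $Y$ one element $y$ with $\zeta_y\in\{\zeta_1,\dots,\zeta_h\}$. Let $Y_i$ be the set of those chosen elements for which $\zeta_y=\zeta_i$.

We check the hypotheses of Lemma~\ref{lem:weil} for $E_i$ and $Y_i$. The elements of $Y_i$ are pairwise non-conjugate, and they lie outside $E_i$ by Proposition~\ref{prop:eigen}\,b). For $y\in Y_i$ we have $E_i(y)=k(y)$, because $\zeta_i$ is a power of $y$. By (\ref{eq:div}) and (\ref{eq:hyp}), $\ell-1$ divides $\deg y$, so $\ell$ divides $|k(y)^\times|$. Lastly, Proposition~\ref{prop:eigen} gives
\[
|Y_i|\le R(2n+2)^R,\qquad \sum_{y\in Y_i}[k(y):E_i]\le|Y|\le R^{2n+1},\qquad \sqrt{|E_i|}\ge2^{2^{n-2}},
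\]
so the required inequality follows from (\ref{eq:n}). We obtain elements $c_i\in E_i^\times$ such that
\begin{equation}\label{eq:nonpower}
c_iy-1\ \text{ is not an $\ell$-th power in }k(y)\quad\text{for all }y\in Y_i .
\end{equation}

Let $W$ be the product of the minimal polynomials of $\zeta_1,\dots,\zeta_h$. By the Chinese remainder theorem there is $U\in k[T]$ with $U(\zeta_i)=c_i^{-1}$ for all $i$, and $U$ is prime to $W$. Proposition~\ref{prop:charpoly} yields a monic polynomial $M$ with $M(0)\ne0$ and $M(\zeta_i)=c_i^{-1}$ whose roots all have order divisible by $\ell^a$. We put $L=L_{M,D}$.

Finally, choose $e\ge1$ such that the order of $q$ modulo $\ell^{e+1}$ is divisible by $\ell^a$, and define
\begin{equation}\label{eq:f}
f(X)=L\bigl(X^{\ell^e}+1\bigr)^{R^{2n}} .
\end{equation}

\begin{prop}\label{prop:l}
The polynomial (\ref{eq:f}) is a substitution, and $\ell^a$ divides $\deg z$ for all $z\in f^{-1}(B)$.
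\end{prop}

\begin{proof}
As $p\nmid\ell R$, the polynomial $f$ is a composite of three substitutions. Consider
\[
K=\{x\in\kbar\mid \ell^a\nmid\deg x\}.
\]
This is the union of the fields $\F_{q^j}$ with $\ell^a\nmid j$. These integers $j$ are closed under least common multiples, so $K$ is a field. By Lemma~\ref{lem:frob}\,a) and the choice of $M$, the only root of $L$ in $K$ is $0$. Hence $L$ is injective on $K$.

Suppose that $z\in K$ and $f(z)\in B$. Then $x=z^{\ell^e}+1$ and $y=L(x)$ lie in $K$, and $y\in Y$. All three maps are defined over $k$, so after replacing $z$ by a conjugate we may assume that $y\in Y_i$ for some $i$. The scalar $c_i$ lies in $E_i\subseteq\F_{q^D}$, whence $(c_iy)^{q^D}=\zeta_i\cdot c_iy$. Lemma~\ref{lem:frob}\,b) now gives
\[
L(c_iy)=M(\zeta_i)\,c_iy=y=L(x).
\]
Since $c_iy\in k(y)\subseteq K$, injectivity implies $x=c_iy$, that is,
\[
z^{\ell^e}=c_iy-1 .
\]
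An element of $k(y)^\times$ of order prime to $\ell$ is an $\ell$-th power. So by (\ref{eq:nonpower}), the right hand side is nonzero and has order divisible by $\ell$. It follows that $\ell^{e+1}$ divides $\ord z$, and therefore $q^{\deg z}\equiv1\pmod{\ell^{e+1}}$. By the choice of $e$, this forces $\ell^a\mid\deg z$, contradicting $z\in K$.
\end{proof}

\subsection{Arbitrary $N$}

\begin{thm}\label{thm:main}
Let $P\in k[T]$ satisfy $P(t_0)\ne0$ for some $t_0\in k$, and let $N\ge1$. Then there is a substitution $f\in k[X]$ with the following properties.
\begin{enumerate}
\item Every irreducible factor of $P(f(X))$ has degree divisible by $N$.
\item $P(f(X))$ is the norm of a polynomial in $\F_{q^N}[X]$.
\end{enumerate}
\end{thm}

\begin{proof}
a) The substitution $X^q-X+t_0$ maps all of $k$ to $t_0$. After applying it, we may assume that $P$ has no root in $k$. It thus suffices to prove the following claim: for every finite stable set $B$ disjoint from $k$ there is a substitution $f$ such that $N\mid\deg z$ for all $z\in f^{-1}(B)$.

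The claim is trivial if $B$ is empty or $N=1$. We use induction on the largest prime factor $\ell$ of $N$. Write $N=\ell^aN'$ with $\ell\nmid N'$. All prime factors of $(\ell-1)N'$ are smaller than $\ell$. Hence there is a substitution $f_1$ such that all elements of $B_1=f_1^{-1}(B)$ have degree divisible by $(\ell-1)N'$. The set $B_1$ is finite, stable and disjoint from $k$, and it satisfies (\ref{eq:hyp}). Proposition~\ref{prop:p} or Proposition~\ref{prop:l} gives a substitution $f_2$ such that all elements of $f_2^{-1}(B_1)$ have degree divisible by $\ell^a$. By (\ref{eq:div}), $f=f_1\circ f_2$ proves the claim.

b) A monic irreducible polynomial of degree divisible by $N$ splits into $N$ conjugate factors over $\F_{q^N}$, and is the norm of any one of them. Every constant is a norm as well.
\end{proof}

\noindent
The hypothesis on $P$ is necessary for a) when $N\ge2$: if $P$ vanishes on $k$, then $X$ divides $P(f(X))$ for every $f$. As an example of b), if $q\equiv3\pmod4$ and $N=2$, then $P(f(X))$ is a sum of two squares in $k[X]$.

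\section{Rational Splitting Fields for Brauer Classes}\label{sec:brauer}

\subsection{Prescribing Local Degrees}

The hypothesis of Theorem~\ref{thm:main} can be dropped if ramification is taken into account. By the local degree of a place in a finite extension we mean the degree of the extension of completions.

\begin{thm}\label{thm:local}
Let $k(t)$ be a rational function field over $k$.
\begin{enumerate}
\item Let $\Sigma$ be a finite set of places of $k(t)$ and $N\ge1$. There is a substitution $t=f(x)$ such that every place of $k(x)$ above $\Sigma$ has local degree over $k(t)$ divisible by $N$.
\item Let $F/k(t)$ be a finite extension and $\alpha\in\Br(F)$. There is a substitution $t=f(x)$ such that $\alpha$ vanishes over every compositum of $F$ and $k(x)$ over $k(t)$.
\end{enumerate}
\end{thm}

\begin{proof}
a) We may assume that $p\mid N$. First substitute $t=s^N(1+s+s^N)$, which has derivative $s^N$. The places $s=0$ and $s=\infty$ have ramification indices $N$ and $2N$, so all places above them will have the required property. The remaining places of $k(s)$ above $\Sigma$ are given by monic irreducible polynomials $P_1,\dots,P_m$ with $P_i(0)\ne0$. Apply Theorem~\ref{thm:main} to $P=\prod P_i$ and the integer $N\prod\deg P_i$. For the resulting substitution $s=f_1(x)$, every place of $k(x)$ above $P_i$ has residue degree over $P_i$ divisible by $N$.

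b) Let $m=[F:k(t)]$ and let $j$ be the order of $\alpha$. Let $\Sigma$ consist of the places of $k(t)$ below those where $\alpha$ has a nonzero invariant. Apply a) with $N=j\cdot m!$. Every place of the compositum above $\Sigma$ then has local degree over $k(t)$ divisible by $j\cdot m!$. The local degrees of $F/k(t)$ are at most $m$, so they divide $m!$. Hence the place has local degree over $F$ divisible by $j$, and all local invariants of $\alpha$ become zero.
\end{proof}

\subsection{A Field of Dimension One}

A field has \emph{dimension at most one} if all its finite extensions have trivial Brauer group \cite[II \S3.1]{Serre}.

\begin{cor}\label{cor:tower}
There is a chain $k(t)=K_0\subset K_1\subset\cdots$ of finite extensions, each $K_n$ being a rational function field over $k$, whose union $\Omega$ is perfect and has dimension at most one.
\end{cor}

\begin{proof}
We work in an algebraic closure of $K_0$, which is countable. There are only countably many pairs $(F,\alpha)$ with $F/K_0$ finite and $\alpha\in\Br(F)$. Enumerate them as $(F_n,\alpha_n)$, $n\ge0$. Given $K_n$, Theorem~\ref{thm:local}\,b) provides a finite extension $k(x)$ of $K_n$ such that $\alpha_n$ vanishes over $F_nk(x)$. Put $K_{n+1}=k(x^{1/p})$. This field contains $K_n^{1/p}$, so $\Omega$ is perfect. A Brauer class over a finite extension $\Omega'$ of $\Omega$ comes from some pair $(F_n,\alpha_n)$ with $F_n\subseteq\Omega'$. It therefore already vanishes over $F_nK_{n+1}\subseteq\Omega'$.
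\end{proof}

\section{Unirationality and $R$-Equivalence}\label{sec:geom}

\subsection{Conic Bundles and Severi--Brauer Fibrations}

A Severi--Brauer variety over a field is a projective space if and only if its Brauer class vanishes, and this happens if and only if it has a rational point \cite[Ch.~5]{GS}. Smooth conics are the Severi--Brauer varieties of dimension one. The passage from a rational splitting field to unirationality is Enriques' criterion. Its formulation through local degrees, and a related criterion for $R$-equivalence, can be found in \cite[\S3]{Bou}.

\begin{thm}\label{thm:conic}
Let $k$ be any finite field and $V$ an integral $k$-variety. Let $\pi\colon V\to\PP^1$ be a dominant morphism whose generic fibre is a smooth conic or, more generally, a Severi--Brauer variety. Then
\begin{enumerate}
\item $V$ is separably unirational over $k$.
\item If $V$ is proper and $z_0,z_\infty\in V(k)$ are smooth points, there is a $k$-morphism $\PP^1\to V$ which sends $0$ to $z_0$ and $\infty$ to $z_\infty$. In particular, $R$-equivalence on $V(k)$ is trivial if $V$ is smooth and proper.
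\end{enumerate}
\end{thm}

\begin{proof}
Let $k(t)$ be the function field of the base and $V_\eta$ the generic fibre.

a) By Theorem~\ref{thm:local}\,b), $V_\eta$ becomes a projective space over a finite separable extension $k(x)$ of $k(t)$. The function field of this projective space is purely transcendental over $k$, and it is finite and separable over $k(V)$.

b) Let $i\in\{0,\infty\}$. The completed local ring of $V$ at $z_i$ is a power series ring $k[[u_1,\dots,u_m]]$. A uniformizer of $\PP^1$ at $\pi(z_i)$ pulls back to a nonzero element of its maximal ideal. Choose positive integral weights $w_j$ for which exactly one monomial of this series has minimal weight, and substitute $u_j=u^{w_j}$. We obtain a point $\gamma_i\in V(k[[u]])$ which reduces to $z_i$ and whose $t$-coordinate $t_i\in k((u))$ is not constant.

The generic point of $\gamma_i$ maps into $V_\eta$, where $\pi$ is smooth. Moreover, the reduction map $V(k((u)))=V(k[[u]])\to V(k)$ is locally constant. By the implicit function theorem there is thus a neighbourhood $O_i\subset k((u))\setminus k$ of $t_i$ such that every element of $O_i$ is the $t$-coordinate of a point of $V(k((u)))$ which reduces to $z_i$.

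By weak approximation in $k(s)$, choose $g\in k(s)$ whose expansion in $u=s-c$ lies in $O_0$ for every $c\in k$, and whose expansion in $u=1/s$ lies in $O_\infty$. Then $g$ is not constant. Let $V'$ be the base change of $V_\eta$ along $t=g(s)$, and let $\alpha\in\Br(k(s))$ be its class. By construction, $V'$ has a point over the completion of $k(s)$ at each place of degree one. As a point of $V$, it reduces to $z_0$ if the place is finite and to $z_\infty$ otherwise. In particular, $\alpha$ has invariant zero at all these places.

The places where $\alpha$ has a nonzero invariant are therefore given by monic irreducible polynomials $P_1,\dots,P_r$ without roots in $k$. Apply Theorem~\ref{thm:main} to $\prod P_j$, with $N$ equal to the order of $\alpha$ times $\prod\deg P_j$. The resulting substitution $s=f(x)$ kills all local invariants of $\alpha$. So $V'$ becomes a projective space over $k(x)$.

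Since $f$ is a polynomial over $k$, the place $x=0$ lies above the finite place $s=f(0)$ of degree one, and $x=\infty$ lies above $s=\infty$. Hence $V'$ has a $k((x))$-point which reduces to $z_0$ and a $k((1/x))$-point which reduces to $z_\infty$. By weak approximation on projective space, there is a point of $V'(k(x))$ with both of these reductions. As $V$ is proper, it defines the required morphism $\PP^1\to V$.
\end{proof}

\begin{rem}\label{rem:double}
Let $q$ be odd, $\varepsilon\in k^\times$ a nonsquare and $d\ge3$ an odd integer. The conic bundle
\[
y^2-\varepsilon z^2=t^{q^d}-t
\]
is unirational by Theorem~\ref{thm:conic}, but no composite of double covers $\PP^1\to\PP^1$ over $k$ splits its generic fibre. Indeed, its Brauer class has invariant $1/2$ at every place of degree $d$. A double cover is unramified at each point of degree $d$ of its source, and maps it to a point of degree $d$. So the class still has invariant $1/2$ at every place of degree $d$ after the pullback.
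\end{rem}

\subsection{Fibrations into Homogeneous Spaces}

By a homogeneous space of a smooth connected linear algebraic group $G$ we mean a nonempty smooth variety on which $G$ acts, transitively on geometric points. We use two results over a perfect field $\Omega$. First, $G$ is unirational over $\Omega$ \cite[Thm.~18.2]{Borel}. Second, if $\Omega$ has dimension at most one, then every homogeneous space of $G$ has an $\Omega$-point, by theorems of Steinberg and Springer \cite[III \S\S2.3--2.4]{Serre}.

\begin{thm}\label{thm:hom}
Let $V$ be an integral variety over a finite field $k$. Let $V\to\PP^1$ be a dominant morphism whose generic fibre is birational to a homogeneous space $H$ of a smooth connected linear algebraic group $G$ over $k(t)$. Then $V$ is unirational over $k$.
\end{thm}

\begin{proof}
Let $\Omega=\bigcup K_n$ be the field from Corollary~\ref{cor:tower}. Then $H$ has an $\Omega$-point, and its orbit map $G_\Omega\to H_\Omega$ is surjective. Hence there is a dominant rational map $\PP^m_\Omega\dashrightarrow H_\Omega$ for some $m$. It is defined over some $K_n$. Thus $k(V)$ embeds into $K_n(y_1,\dots,y_m)$, which is purely transcendental over $k$.
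\end{proof}

\noindent
This covers, for instance, all varieties $N_{F/k(t)}(x)=P(t)$, where $F/k(t)$ is a finite separable extension, $N_{F/k(t)}$ is its norm form and $P\in k(t)^\times$. Their generic fibres are torsors under tori.

\subsection{Rational Surfaces}

\begin{cor}\label{cor:surfaces}
Let $V$ be a smooth projective geometrically rational surface over a finite field $k$. Then $V$ is unirational over $k$, except possibly if it is $k$-birational to a del Pezzo surface of degree one and Picard rank one.
\end{cor}

\begin{proof}
By \cite[Thm.~1]{Isk79}, $V$ is $k$-birational to a conic bundle over a smooth curve of genus zero or to a del Pezzo surface of Picard rank one. In the first case the base is $\PP^1$ because $k$ is finite, and Theorem~\ref{thm:conic} applies. Del Pezzo surfaces over finite fields are known to be unirational in degree at least three \cite{Manin,Kollar,Knecht} and in degree two \cite{STVA,FvL}.
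\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Albert and A.~Maier, \emph{Additive polynomials for finite groups of Lie type}, Israel J. Math. 186 (2011).

\bibitem{Borel} A.~Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem{Bou} E.~Boughattas, \emph{Unirationality and $R$-equivalence for conic bundles over quasi-finite fields}, arXiv:2410.19686.

\bibitem{CLOP} I.~Cheltsov, K.~Loginov, D.~Orlov and Yu.~Prokhorov, \emph{Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435.

\bibitem{FvL} D.~Festi and R.~van Luijk, \emph{Unirationality of del Pezzo surfaces of degree 2 over finite fields}, Bull. Lond. Math. Soc. 48 (2016).

\bibitem{GS} P.~Gille and T.~Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, Cambridge University Press, 2006.

\bibitem{Hall} C.~Hall, \emph{$L$-functions of twisted Legendre curves}, J. Number Theory 119 (2006).

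\bibitem{Isk67} V.\,A.~Iskovskikh, \emph{Rational surfaces with a pencil of rational curves}, Mat. Sb. 74 (1967).

\bibitem{Isk79} V.\,A.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem{Knecht} A.~Knecht, \emph{Degree of unirationality for del Pezzo surfaces over finite fields}, J. Th\'eor. Nombres Bordeaux 27 (2015).

\bibitem{Kollar} J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu 1 (2002).

\bibitem{KM} J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. 139 (2017).

\bibitem{KS} J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003).

\bibitem{Manin} Yu.\,I.~Manin, \emph{Cubic Forms}, 2nd ed., North-Holland, 1986.

\bibitem{Matzat} B.\,H.~Matzat, \emph{Frobenius modules and Galois groups}, in: Galois Theory and Modular Forms, Kluwer, 2004.

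\bibitem{Mestre} J.-F.~Mestre, note in C. R. Acad. Sci. Paris S\'er. I Math. 322 (1996), MR1381777; the bound is quoted from \cite[\S1]{Bou}.

\bibitem{Pollack} P.~Pollack, \emph{An explicit approach to Hypothesis H for polynomials over a finite field}, in: Anatomy of Integers, CRM Proc. Lecture Notes 46, Amer. Math. Soc., 2008.

\bibitem{Reis} L.~Reis, \emph{Factorization of a class of composed polynomials}, arXiv:1809.01762.

\bibitem{Rosen} M.~Rosen, \emph{Number Theory in Function Fields}, Springer, 2002.

\bibitem{STVA} C.~Salgado, D.~Testa and A.~V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree 2}, J. Lond. Math. Soc. 90 (2014).

\bibitem{Serre} J.-P.~Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem{Wan} D.~Wan, \emph{Generators and irreducible polynomials over finite fields}, Math. Comp. 66 (1997).

\bibitem{Weil} A.~Weil, \emph{Basic Number Theory}, 3rd ed., Springer, 1974.

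\bibitem{Yan} V.\,I.~Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles over large arithmetic fields}, Ast\'erisque 209 (1992), 311--320.

\end{thebibliography}

\end{document}
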